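\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{openprob}[thm]{Open problem}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\textup{(\alph{enumi})}}
\renewcommand{\labelenumi}{\theenumi}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\setm}{\setminus}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}

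\begin{document}

\title{Finite variation of $p$-harmonic functions at prime ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small
{\bf Abstract}.
Bourgain proved that a positive harmonic function in the disk has finite
variation along some radius. We prove the nonlinear version of this theorem.
If an inner uniform domain in a metric space has uniformly fat complement, then
every positive $p$-harmonic function, and even every positive quasiminimizer,
has finite nontangential variation at a dense set of prime ends. This set has
positive Hausdorff dimension when the prime end boundary is uniformly perfect.
A corresponding result holds in every bounded simply connected planar domain.
For harmonic functions in chord-arc domains in $\R^n$ we obtain the exact
dimension $n-1$. The results do not extend to John domains: we construct a planar
John domain with fat complement and a bounded harmonic function which has no limit
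along any nontangential curve.
}

\bigskip
\noindent
{\small \emph{Key words and phrases}:
Bourgain point, Fatou theorem, inner uniform domain, John domain,
Mazurkiewicz distance, metric space, $p$-harmonic function, prime end,
quasiminimizer, radial variation.
}

\tableofcontents

\section{Introduction}

By Fatou's theorem, a positive harmonic function $u$ in the unit disk $\D$ has
a finite nontangential limit at almost every $\xi\in\bdy\D$. It is much harder
to decide whether the convergence is ever absolute, i.e.\ whether
\begin{equation} \label{eq-radial}
   \int_0^1 |\nabla u(r\xi)|\,dr<\infty
\end{equation}
for some $\xi$. Rudin~\cite{Ru} showed in 1955 that the integral can diverge
almost everywhere, even if $u$ is the real part of a bounded analytic function.
Whether it can diverge everywhere remained open until
Bourgain~\cite{Bo1},~\cite{Bo2} proved that \eqref{eq-radial} holds on a set of
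dimension one. His theorem was extended to half-spaces by O'Neill~\cite{ON}, to
$C^2$ domains by Mozolyako--Havin~\cite{MH} and to Lipschitz domains by
M\"uller--Riegler~\cite{MR}. For dimension estimates and further refinements see
Fromherz--M\"uller--Riegler~\cite{FMR} and Fromherz~\cite{Fr}. These proofs rest
on the representation of $u$ by the Poisson or Martin kernel.

There is no such representation for the $p$-Laplacian when $p\ne2$, and
Wolff~\cite{Wo} and Lewis~\cite{Le} showed that Fatou's theorem then fails.
Manfredi--Weitsman~\cite{MW} and
Fabes--Garofalo--Mar\'in-Malave--Salsa~\cite{FGMS} proved that in sufficiently
regular Euclidean domains, limits nevertheless exist on a set of positive
dimension. They regard $u$ as a solution of a linear equation in nondivergence
form, which is not possible in metric spaces or for quasiminimizers. Finite
variation has been obtained for $p$-harmonic functions on trees, see
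Cant\'on--Fern\'andez--Pestana--Rodr\'iguez~\cite{CFPR} and
Kaufman--Wu~\cite{KW}. As far as we know, \eqref{eq-radial} has not been proved
for any $p\ne2$, not even in the disk.

Adamowicz--Bj\"orn--Bj\"orn--Shanmugalingam~\cite{ABBS} introduced prime ends in
metric spaces as a geometric substitute for the Martin boundary in nonlinear
potential theory. A basic test for such a boundary is whether an arbitrary positive
$p$-harmonic function has any boundary values on it. Our aim is to show that it
does, in the strong sense of Bourgain, and to see how far this is true.

The main result, Theorem~\ref{thm-main}, says that in an inner uniform domain
with uniformly fat complement, every positive quasiminimizer has finite variation
in all nontangential cones at a dense set of prime ends, with a lower bound for
the dimension of this set. In particular, \emph{every positive $p$-harmonic
function in the unit ball of $\R^n$, $n\ge2$, $1<p<\infty$, satisfies
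\eqref{eq-radial} on a set of dimension at least $\tau(n,p)>0$}. The theorem
seems to be new also for linear equations with measurable coefficients and for
harmonic functions in the von Koch snowflake. Theorem~\ref{thm-plane} gives the
same conclusion in Carath\'eodory's setting of arbitrary bounded simply connected
planar domains. Theorem~\ref{thm-chord-arc} determines the dimension for harmonic
functions in chord-arc domains, which include all Lipschitz domains. In the
opposite direction, Theorem~\ref{thm-John} shows that in a John domain a bounded
harmonic function may fail to converge along every nontangential curve.

The idea of playing $u$ off against a small multiple of a smoothed variation goes
back to Bourgain, see also Jones--M\"uller~\cite{JM}. We use it without kernels
or boundary measures. We minimize the sum of $u$ and a weighted variation over a
large compact set, and show that the minimum is attained close to the boundary.
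The only properties of $u$ that enter are Harnack's inequality and the H\"older
decay at the boundary.

The paper is organized in the following way. Section~\ref{sect-prelim} contains
background material, and in Section~\ref{sect-results} we state the positive
results and discuss their sharpness. In Section~\ref{sect-uniform} we formulate
the two properties just mentioned in general uniform spaces. The minimization is
carried out in Section~\ref{sect-min}, and the positive results are deduced from
it in Section~\ref{sect-size}. Section~\ref{sect-John}, which can be read
independently, contains the counterexample. The two properties are verified for
quasiminimizers in an appendix.

\section{Preliminaries}
\label{sect-prelim}

Let $1<p<\infty$. We refer to Bj\"orn--Bj\"orn~\cite{BB} for the Newtonian space
$N^{1,p}$, the minimal $p$-weak upper gradient $g_u$ and the variational capacity
$\capa_p$. On $\R^n$ we have $g_u=|\nabla u|$.

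\medskip

\emph{We assume that $(X,d)$ is a complete metric space with a doubling measure
$\mu$ supporting a $p$-Poincar\'e inequality, and that $\Om\ne X$ is a bounded
domain in $X$. We write $\de(x)=\dist(x,X\setm\Om)$.}

\begin{deff}
A continuous function $u\in N^{1,p}_{\rm loc}(\Om)$ is \emph{$K$-quasiharmonic}
if
\[
   \int_{\{\phi\ne0\}} g_u^p\,d\mu\le K\int_{\{\phi\ne0\}} g_{u+\phi}^p\,d\mu
\]
for all Lipschitz functions $\phi$ with compact support in $\Om$. It is
\emph{$p$-harmonic} if $K=1$.
\end{deff}

Continuous solutions of divergence form equations of $p$-Laplace type with
measurable coefficients are quasiharmonic. If $u$ is $K$-quasiharmonic, then so is
$au+b$ for $a,b\in\R$.

\begin{deff}
The set $X\setm\Om$ is \emph{uniformly $p$-fat} if there are $c,r_0>0$ such that
\[
  \capa_p(B(x,r)\setm\Om,B(x,2r))\ge c\capa_p(B(x,r),B(x,2r))
\]
for all $x\in X\setm\Om$ and $0<r<r_0$.
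\end{deff}

In $\R^n$ this follows from the exterior corkscrew condition, and it is automatic
if $p>n$. In the plane it holds for all $p>1$ if each set $B(x,r)\setm\Om$ as
above contains a continuum with diameter comparable to $r$. In particular it
holds for simply connected domains.

The \emph{Mazurkiewicz distance} $d_M(x,z)$ is the infimum of the diameters of
the connected subsets of $\Om$ which contain $x$ and $z$. Rectifiable curves
$\ga:[0,l]\to\Om$ are parameterized by arc length.

\begin{deff}
The domain $\Om$ is a \emph{John domain} if there are $x_0\in\Om$ and $A\ge1$
such that every $x\in\Om$ is joined to $x_0$ by a \emph{John curve}, i.e.\ a curve
with $\ga(0)=x$ and $t\le A\de(\ga(t))$ for all $t$. It is \emph{inner uniform}
if, with $\rho=d_M$, any $x,z\in\Om$ can be joined by a curve such that
\begin{equation} \label{eq-uniform}
   l\le A\rho(x,z) \quad\text{and}\quad
   \min\{t,l-t\}\le A\de(\ga(t)) \quad\text{for } 0\le t\le l.
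\end{equation}
\end{deff}

Uniform domains and the slit disk are inner uniform, and inner uniform domains
are John domains. From the theory of prime ends we mainly need the following result.

\begin{thm}[{\cite[Corollary~11.7]{ABBS}}] \label{thm-ABBS}
In a John domain all prime ends have singleton impressions. The prime end closure
$\Om\cup\bdy_P\Om$ is compact, and the identity on $\Om$ extends to a
homeomorphism from it onto the completion of $(\Om,d_M)$.
\end{thm}

We use this to regard $d_M$ as a metric on $\Om\cup\bdy_P\Om$. The boundary is
\emph{uniformly perfect} if there is $A$ such that for every boundary point
$\zeta$ and $0<r\le\diam\Om$, some boundary point has distance between $r/A$ and
$r$ to $\zeta$. Finally, $\HH^\tau$ denotes the $\tau$-dimensional Hausdorff
measure.

\section{Bourgain points and the main results}
\label{sect-results}

Let $\Om$ be inner uniform and $\rho=d_M$. For $\xi\in\bdy_P\Om$ and $a\ge1$ we
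consider the cone with vertex $\xi$ and its dyadic pieces,
\begin{align*}
  \Gamma_a(\xi)&=\{x\in\Om:\rho(x,\xi)\le a\de(x)\},\\
  \Gamma_{a,i}(\xi)&=\{x\in\Gamma_a(\xi):2^{-i}\le\de(x)\le2^{2-i}\}.
\end{align*}

\begin{deff} \label{def-Bourgain}
We call $\xi$ a \emph{Bourgain point} of a continuous function $u:\Om\to\R$ if
\[
   \sum_{i=0}^\infty \osc_{\Gamma_{a,i}(\xi)} u<\infty
   \quad\text{for every } a\ge1.
\]
\end{deff}

For large $a$ and $i$, consecutive pieces overlap, see Lemma~\ref{lem-cork}.
Hence $u$ has a finite \emph{nontangential limit} at each Bourgain point, i.e.\ a
common limit in all the cones, and the definition is invariant under
biLipschitz changes of the metric. If $u$ is $p$-harmonic in $\Om\subset\R^n$,
then the interior estimate
$\de(x)|\nabla u(x)|\le C\osc_{B(x,\de(x)/4)}u$ shows that
\[
   \int_\ga|\nabla u|\,ds<\infty
\]
for every John curve $\ga$ starting at a Bourgain point. In the ball this
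includes \eqref{eq-radial}.

\begin{thm} \label{thm-main}
Assume that $\Om$ is inner uniform and that $X\setm\Om$ is uniformly $p$-fat.
Let $u$ be $K$-quasiharmonic in $\Om$ and bounded from below. Then the Bourgain
points of $u$ are dense in $\bdy_P\Om$.

If moreover $\bdy_P\Om$ is uniformly perfect, then they form a set of positive
$\HH^\tau$-measure in every nonempty open subset of $\bdy_P\Om$. Here $\tau>0$
depends only on $p$, $K$ and the constants in the assumptions on $X$ and $\Om$.
\end{thm}

In the plane no regularity is needed if the domain is simply connected. Recall
that a conformal map $\varphi:\D\to\Om$ identifies $\bdy\D$ with the set of
Carath\'eodory prime ends of $\Om$.

\begin{thm} \label{thm-plane}
Let $\varphi$ map $\D$ conformally onto a bounded domain $\Om\subset\R^2$, and
let $u$ be $K$-quasiharmonic in $\Om$ and bounded from below. Then every arc of
$\bdy\D$ contains a set of positive $\HH^\tau$-measure, $\tau=\tau(p,K)>0$, of
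points $\xi$ such that
\begin{enumerate}
\item $\xi$ is a Bourgain point of $u\circ\varphi$\textup{;}
\item the geodesic $\ga_\xi=\varphi([0,\xi))$ is rectifiable, and thus determines
a prime end with singleton impression in the sense of\/ \textup{\cite{ABBS}}.
\end{enumerate}
If $u$ is $p$-harmonic, then $\int_{\ga_\xi}|\nabla u|\,ds<\infty$ for these $\xi$.
\end{thm}

A \emph{chord-arc domain} in $\R^n$ is a uniform domain which satisfies the
exterior corkscrew condition and has Ahlfors $(n-1)$-regular boundary. For such
domains $d_M$ is comparable to the Euclidean metric and $\bdy_P\Om=\bdy\Om$.

\begin{thm} \label{thm-chord-arc}
Let $u$ be a positive harmonic function in a bounded chord-arc domain
$\Om\subset\R^n$, $n\ge2$. Then the Bourgain points of $u$ form a set of Hausdorff
dimension $n-1$ in every nonempty open subset of $\bdy\Om$.
\end{thm}

By Rudin's example, this set can have zero surface measure. The following
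examples explain the form of Theorem~\ref{thm-main}.

\begin{example}
In the punctured disk with $p=2$, the origin is an isolated prime end at which
$\log(1/|x|)$ tends to infinity. Density thus fails without fatness.
\end{example}

\begin{example}
By Tukia~\cite{Tu}, there is a quasiconformal map $f$ of $\D$ onto itself which
takes a set $E\subset\bdy\D$ of arbitrarily small dimension to a set of full
length. Let $v$ be a positive harmonic function tending to infinity on the null
set $\bdy\D\setm f(E)$. Then $v\circ f$ is quasiharmonic with $p=2$, and all its
Bourgain points lie in $E$. Hence $\tau$ cannot be independent of $K$.
\end{example}

\section{Uniform spaces and chains of balls}
\label{sect-uniform}

\emph{In this and the next section, $(\Om,\rho)$ is any noncomplete metric space
with diameter $1$, whose completion $\overline\Om$ is compact and contains $\Om$
as an open set. We let $\bdy\Om=\overline\Om\setm\Om$ and
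$\de(x)=\dist(x,\bdy\Om)$, take balls in $\overline\Om$, and assume that any two
points can be joined as in \eqref{eq-uniform}, with $A\ge4$.}

\medskip

Cones and Bourgain points are defined as before. For a continuous function
$u:\Om\to\R$ and $x,z\in\Om$, let
\[
  \psi(x)=\sup_{B(x,\de(x)/A)}|u-u(x)|
  \quad\text{and}\quad
  \Theta(x,z)=1+\frac{\rho(x,z)}{\min\{\de(x),\de(z)\}}.
\]

\begin{deff}
The function $u$ satisfies the \emph{Harnack condition} (H) if
\[
   \psi(x)\le A\Bigl(u(x)-\inf_{B(x,\de(x)/2)}u\Bigr)
   \quad\text{for all } x\in\Om.
\]
It satisfies the \emph{decay condition} (D), with exponent $0<\sigma\le1$, if
\[
   t-u(x)\le A\Bigl(\frac{\de(x)}{r}\Bigr)^\sigma\sup_{G\cap B(x,r)}(t-u)_+
\]
whenever $G\Subset\Om$ is open, $x\in G$, $r>0$, $t\in\R$ and $u\ge t$ on
$B(x,r)\cap\bdy G$.
\end{deff}

\begin{lem} \label{lem-cork}
If $\xi\in\bdy\Om$ and $0<r\le1$, then there is $x\in\Om$ with
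$\rho(x,\xi)\le r$ and $\de(x)=r/8A$.
\end{lem}

\begin{proof}
Join a point in $\Om\cap B(\xi,r/8A)$ to a point at distance at least $\frac14$
from it, as in \eqref{eq-uniform}. Then $\de(\ga(0))<r/8A\le\de(\ga(r/8))$, and we
can take $x\in\ga([0,r/8])$.
\end{proof}

\begin{lem} \label{lem-chain}
For all $x,z\in\Om$ there is a set $\TT(x,z)\subset\Om$ with the following
properties, where $C$ depends only on $A$.
\begin{enumerate}
\item \label{ch-a}
Every $x'\in\TT(x,z)$ satisfies $\rho(x,x')\le2A\rho(x,z)+\de(x)$ and
\[
   \min\{\de(x)+\rho(x,x'),\,\de(z)+\rho(z,x')\}\le7A\de(x').
\]
\item \label{ch-b}
There are points $x=x_0,\ldots,x_N=z$ in $\TT(x,z)$ such that
$x_{k+1}\in B(x_k,\de(x_k)/A)$ and $N\le C\log2\Theta(x,z)$.
\item \label{ch-c}
If $u$ satisfies \textup{(H)} and $u\ge t$ on $\TT(x,z)$, then
\[
    u(z)-t+\psi(z)\le C\Theta(x,z)^C(u(x)-t).
\]
\end{enumerate}
\end{lem}

\begin{proof}
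Let $\ga$ join $x$ to $z$ as in \eqref{eq-uniform} (it is constant if $x=z$), and
let $\TT(x,z)$ be the union of the balls $B(w,\de(w)/2)$, $w\in\ga$. For $s\le l/2$
we have $\de(\ga(s))\ge\max\{s/A,\de(x)-s\}$ and hence
\[
   \de(x)+s\le3A\de(\ga(s)).
\]
A symmetric estimate holds on the other half of $\ga$. Together with
$\de(\ga(s))\le\de(x)+s$ this gives \ref{ch-a}. It also gives
$\int_\ga\de^{-1}\,ds\le C\log2\Theta(x,z)$, and \ref{ch-b} follows by taking
steps of length $\de(x_k)/2A$ along $\ga$. In \ref{ch-c}, condition (H) yields
$\psi(x_k)\le A(u(x_k)-t)$ and thus $u(x_{k+1})-t\le(1+A)(u(x_k)-t)$. It remains to
iterate.
\end{proof}

Given $R\ge4$ and $0<\eta<1$, we associate with $z\in\Om$ the \emph{box}
\[
   Q(z)=\{x\in\Om:\rho(x,z)<R\de(z) \text{ and } \de(x)\ge\eta\de(z)\}.
\]
Its \emph{bottom} consists of those $x\in Q(z)$ for which $\de(x)=\eta\de(z)$.
The next lemma says that a small ball on the bottom can be ignored in (D). It is
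only needed for the dimension estimate.

\begin{lem} \label{lem-small-ball}
Assume that $\bdy\Om$ is uniformly perfect with constant $A$ and that $u$
satisfies \textup{(H)} and \textup{(D)}. Let $R\ge4$, and let $\eta$ be small
enough, depending only on $A$, $\sigma$ and $R$. Let $z\in\Om$, $y=\de(z)$,
$\zeta\in\bdy\Om$ and $S\ge0$. If $u\ge t-S$ in $Q(z)$, and $u\ge t$ on the bottom
of $Q(z)$ outside $B(\zeta,3\eta^{1/2}y)$, then
\[
    t-u(z)\le3AR^{-\sigma}S.
\]
\end{lem}

\begin{proof}
Let $G=\{x:\de(x)>\eta y\}$. If $\rho(z,\zeta)\ge3Ry/4$, then we apply (D) to $G$
and $B(z,Ry/2)$. We can therefore assume that $B(z,Ry)$ contains the closed ball
with center $\zeta$ and radius $y$. For $0<r\le y$, let
\[
   m(r)=\sup\{(t-u(x))_+:\rho(x,\zeta)=r \text{ and } \de(x)\ge\eta y\}\le S,
\]
where $\sup\varnothing=0$. We claim that there are $\la\ge4A$ and $\theta<1$,
depending only on $A$ and $\sigma$, such that
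\begin{equation} \label{eq-three}
   m(r)\le\theta m^*, \quad\text{where } m^*=\sup_{r/\la\le r'\le\la r}m(r'),
\end{equation}
whenever $3\eta^{1/2}\la y\le r\le y/\la$.

Define $\kappa$ by $A(2\kappa)^\sigma=\frac12$. Condition (D) in $B(x,r'/2)$
shows that
\begin{equation} \label{eq-half}
   t-u(x)\le\tfrac12m^* \quad\text{if } r':=\rho(x,\zeta)\in[r/2A,2r]
   \text{ and } \eta y\le\de(x)\le\kappa r'.
\end{equation}
(For $\de(x)=\eta y$ this is part of the assumptions.) It remains to treat points
$x$ with $\rho(x,\zeta)=r$ and $\de(x)>\kappa r$. Choose $\zeta'\in\bdy\Om$ with
$r/A\le\rho(\zeta,\zeta')\le r$, and then $x'$ with
$\rho(x',\zeta')\le\kappa r/2A$ and $\de(x')=\kappa r/16A^2$. If $\la$ is large,
then by Lemma~\ref{lem-chain}\,\ref{ch-a}, all $w\in\TT(x,x')$ satisfy
\[
   \eta y\le r/\la\le\de(w)\le\rho(w,\zeta)\le\la r.
\]
Thus $u\ge t-m^*$ on $\TT(x,x')$, and \eqref{eq-half} applies to $x'$.
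Lemma~\ref{lem-chain}\,\ref{ch-c} gives
\[
    \tfrac12m^*\le u(x')-t+m^*\le C(u(x)-t+m^*),
\]
which proves \eqref{eq-three}.

Starting from $r_1=\eta^{1/4}y$, we can iterate \eqref{eq-three} $k$ times if
$3\la^k\eta^{1/4}\le1$. For small $\eta$ we get $m(r_1)\le R^{-\sigma}S$. Now apply
(D) to the set $\{x\in G:\rho(x,\zeta)>r_1\}$ and the ball $B(z,Ry)$, with $t$
replaced by $t-R^{-\sigma}S$.
\end{proof}

\section{Penalties and the minimization argument}
\label{sect-min}

To steer the minimum away from a given small set, we use auxiliary functions of
the following kind.

\begin{deff} \label{def-penalty}
A lower semicontinuous function $W:\Om\to(0,\infty)$ is a \emph{penalty} for $u$
if $W(x)\le C\Theta(x,z)^CW(z)$ for some $C$ and all $x,z\in\Om$, and if there are
$0<\al\le\frac12$, $R\ge4$ and $0<\eta<1$ such that for all $z\in\Om$ and $a\ge0$,
\begin{equation} \label{eq-penalty}
   u(x)+a\Bigl(\frac{\de(x)}{\de(z)}\Bigr)^\al+W(x)<u(z)+\frac78(a+W(z))
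   \quad\text{for some } x\in Q(z).
\end{equation}
\end{deff}

The simplest example is $W=\de^\al$. The following theorem is the core of the paper.

\begin{thm} \label{thm-min}
Assume that $u\ge0$ satisfies \textup{(H)} and that $W$ is a penalty for $u$. Then
the Bourgain points of $u$ at which $W$ has nontangential limit zero are dense in
$\bdy\Om$.
\end{thm}

In the proof we add to $u$ a small multiple of the variation collected above a
point. Each scale is counted with a weight which slowly decreases as the point
moves towards the boundary. At a minimum, Harnack's inequality forces the
contributions from the nearby scales to be negligible. The larger scales change
very little when the point is moved within its box, except through their weights,
and \eqref{eq-penalty} then produces a smaller value.

\begin{proof}
\emph{Step} 1. \emph{The function to be minimized.}
Let $\al$, $R$ and $\eta$ be as in Definition~\ref{def-penalty} and put
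\[
    D=14A \quad\text{and}\quad M=\max\{2DR,(64R)^2\}.
\]
In this proof, $C$ denotes constants which depend only on $A$ and the constants in
Definition~\ref{def-penalty}. In particular, they do not depend on the parameters
$c$, $\Lambda$ and $\eps$ below.

For $i\ge0$, let $h_i=2^{-i}$, $\Om_i=\{w:h_i\le\de(w)<2h_i\}$ and
\[
   s_i(x)=\sup_{w\in\Om_i}(\psi(w)+W(w))e^{-\rho(x,w)/h_i},
   \quad x\in\overline\Om,
\]
with $s_i=0$ if $\Om_i$ is empty. Since $\psi$ and $W$ are bounded on $\Om_i$, the
functions $s_i$ are finite. They are continuous, because
\begin{equation} \label{eq-si}
    s_i(x)\le s_i(z)e^{\rho(x,z)/h_i}.
\end{equation}
Fix $\xi_0\in\bdy\Om$ and $\Lambda>0$, and let $c>0$ be a small constant to be
chosen in Step~3. For $x\in\Om$ we define
\begin{align*}
   T_i(x)&=s_i(x)\Bigl(1+\Bigl(\frac{\de(x)}{h_i}\Bigr)^\al\Bigr), &
   T(x)&=\sum_{i:\,h_i>D\de(x)}T_i(x),\\
   b(x)&=\Lambda\Bigl(\de(x)^\al+\frac{\rho(x,\xi_0)}{16R}\Bigr), &
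   \Pi(x)&=cT(x)+b(x)+W(x).
\end{align*}
The function $u+\Pi$ is lower semicontinuous. For small $\eps>0$, it therefore
attains its minimum over the compact set $\{x:\de(x)\ge\eps\}$ at some point
$z=z_\eps$. We shall show that
\begin{equation} \label{eq-claim}
    y:=\de(z)<7A\eps/\eta.
\end{equation}
Assume that this fails. Then
\begin{equation} \label{eq-minimal}
    u(x)\ge u(z)-(\Pi(x)-\Pi(z)) \quad\text{whenever } \de(x)\ge\eta y/7A.
\end{equation}
Let
\[
   E=\sum_{i:\,h_i\ge\eta y}s_i(z)\Bigl(\frac{y}{h_i}\Bigr)^\al
   \quad\text{and}\quad S=cE+\Lambda y^\al+W(z).
\]

\emph{Step} 2. \emph{The nearby scales.}
We claim that
\begin{equation} \label{eq-near}
    s_j(z)\le CS \quad\text{if } \eta y\le h_j\le My.
\end{equation}
Let $w\in\Om_j$, $L=\rho(z,w)/h_j$ and $x\in\TT(z,w)$. Since
$\rho(z,w)\le L\de(w)$, Lemma~\ref{lem-chain}\,\ref{ch-a} shows that
\begin{equation} \label{eq-tube}
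   \de(x)\ge\frac{\eta y}{7A},\quad
   \rho(z,x)\le7A(1+L)\de(x) \quad\text{and}\quad
   \rho(z,x)+\de(x)\le C(1+L)y.
\end{equation}
Consider an index $i$ which occurs in $T(x)$, so that $h_i>14A\de(x)$. By
\eqref{eq-tube} we have $h_i\ge\eta y$ and $r:=\rho(z,x)/h_i\le(1+L)/2$. Using
\eqref{eq-si}, the inequality $e^r\le1+re^r$ and $y/h_i\le\eta^{-1}(y/h_i)^\al$, we
obtain
\begin{align*}
   T_i(x)&\le s_i(z)+s_i(z)e^r\Bigl(r+\Bigl(\frac{\de(x)}{h_i}\Bigr)^\al\Bigr)\\
   &\le s_i(z)+C(1+L)e^{L/2}s_i(z)\Bigl(\frac{y}{h_i}\Bigr)^\al.
\end{align*}
If $h_i>Dy$, then $s_i(z)\le T_i(z)$ and this term occurs in $T(z)$. Otherwise
$s_i(z)\le Ds_i(z)(y/h_i)^\al$. Summing over $i$ gives
\[
    T(x)-T(z)\le C(1+L)e^{L/2}E.
\]
By \eqref{eq-tube} we also have $b(x)-b(z)\le C(1+L)\Lambda y^\al$ and
$W(x)\le C(1+L)^CW(z)$. Hence \eqref{eq-minimal} yields
\[
    u\ge u(z)-C(1+L)^Ce^{L/2}S \quad\text{on } \TT(z,w).
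\]
As $\Theta(z,w)\le C(1+L)$, Lemma~\ref{lem-chain}\,\ref{ch-c} and the bound for $W$
show that
\[
    (\psi(w)+W(w))e^{-L}\le C(1+L)^Ce^{-L/2}S\le CS.
\]
Taking the supremum over $w\in\Om_j$ proves \eqref{eq-near}.

\emph{Step} 3. \emph{The large scales.}
Let
\[
   a=c\sum_{i:\,h_i>My}s_i(z)\Bigl(\frac{y}{h_i}\Bigr)^\al+\Lambda y^\al
   \quad\text{and}\quad S_0=a+W(z).
\]
There are at most $C$ indices $j$ as in \eqref{eq-near}, and so $S\le S_0+CcS$. For
these $j$ and $x\in Q(z)$ we also have $T_j(x)\le2e^{R/\eta}s_j(z)\le CS$. We can
therefore fix $c$, independently of $\Lambda$ and $\eps$, so small that
$S\le2S_0$ and
\begin{equation} \label{eq-near-small}
   c\sum_{j:\,\eta y\le h_j\le My}T_j(x)\le\frac{S_0}{16}
   \quad\text{for } x\in Q(z).
\end{equation}

Let $x\in Q(z)$. No index with $h_i<\eta y$ occurs in $T(x)$. Every index with
$h_i>My$ occurs in both $T(x)$ and $T(z)$, since $\de(x)\le2Ry$. For such $i$ the
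number $r=\rho(x,z)/h_i$ is at most $1$, and
\[
   4r\le\frac{4Ry}{h_i}\le\frac{4R}{M^{1/2}}\Bigl(\frac{y}{h_i}\Bigr)^\al
     \le\frac1{16}\Bigl(\frac{y}{h_i}\Bigr)^\al.
\]
By \eqref{eq-si} and $e^r\le1+2r$, we have
$T_i(x)\le s_i(z)(1+(\de(x)/h_i)^\al+4r)$, and thus
\[
   T_i(x)-T_i(z)\le s_i(z)\Bigl(\frac{y}{h_i}\Bigr)^\al
   \Bigl(\Bigl(\frac{\de(x)}{y}\Bigr)^\al-\frac{15}{16}\Bigr).
\]
Since $y\le y^\al$, we similarly get
$b(x)-b(z)\le\Lambda y^\al\bigl((\de(x)/y)^\al-\frac{15}{16}\bigr)$. Adding these
estimates and \eqref{eq-near-small} gives
\[
   \Pi(x)-\Pi(z)\le a\Bigl(\frac{\de(x)}{y}\Bigr)^\al+W(x)-\frac78S_0
   \quad\text{for all } x\in Q(z).
\]
In view of \eqref{eq-minimal}, this contradicts \eqref{eq-penalty}. Thus
\eqref{eq-claim} holds.

\emph{Step} 4. \emph{Passing to the boundary.}
By \eqref{eq-claim} and compactness, $z_\eps\to\xi\in\bdy\Om$ along some sequence
$\eps\to0$. Let $x_0\in\Om$ be arbitrary. For small $\eps$ we have
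$\Pi(z_\eps)\le u(x_0)+\Pi(x_0)$, and each fixed index eventually occurs in
$T(z_\eps)$. Hence
\begin{equation} \label{eq-final}
   c\sum_{i=0}^\infty s_i(\xi)+\frac{\Lambda\rho(\xi,\xi_0)}{16R}
   \le(u+cT+W)(x_0)+\Lambda\Bigl(\de(x_0)^\al+\frac{\rho(x_0,\xi_0)}{16R}\Bigr).
\end{equation}
The function $u+cT+W$ does not depend on $\Lambda$. By first choosing $x_0$ close to
$\xi_0$ and then $\Lambda$ large, we can make $\rho(\xi,\xi_0)$ as small as we wish.

For $w\in\Om_i$ in a cone $\Gamma_{a'}(\xi)$ we have
$\psi(w)+W(w)\le e^{2a'}s_i(\xi)$. By \eqref{eq-final}, $W$ thus has
nontangential limit zero at $\xi$. Finally, by Lemma~\ref{lem-chain}, any two points
in $\Gamma_{a',i}(\xi)$ are joined by a chain of boundedly many points, for which
both $\de$ and the distance to $\xi$ are comparable to $h_i$. Therefore
\[
   \osc_{\Gamma_{a',i}(\xi)}u\le C'\sum_{j:\,|j-i|\le C'}s_j(\xi),
\]
where $C'$ depends only on $A$ and $a'$. So $\xi$ is a Bourgain point.
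\end{proof}

\section{The size of the set of Bourgain points}
\label{sect-size}

We now construct penalties. Theorems~\ref{thm-main} and~\ref{thm-plane} will follow
from the next result.

\begin{thm} \label{thm-abstract}
Let $(\Om,\rho)$ be as in Section~\ref{sect-uniform} and assume that $u\ge0$
satisfies \textup{(H)} and \textup{(D)}. Then the Bourgain points of $u$ are dense in
$\bdy\Om$. If $\bdy\Om$ is uniformly perfect with constant $A$, then they form a set
of positive $\HH^\tau$-measure in every nonempty open subset of $\bdy\Om$, where
$\tau=\tau(A,\sigma)>0$.
\end{thm}

\begin{proof}
Let $\al=\sigma/2$ and fix $R\ge4$ such that
\begin{equation} \label{eq-R}
    6AR^{-\sigma}(3R)^\al<\tfrac12.
\end{equation}
Assume that $\eta^\al\le\frac14$, and consider a function $W>0$ such that
\begin{equation} \label{eq-W-box}
    W\le2(3R)^\al W(z) \quad\text{in } Q(z) \text{ for all } z\in\Om.
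\end{equation}
Call a point $x$ on the bottom of $Q(z)$ \emph{exceptional} if
$W(x)>\frac14W(z)$. Suppose that \eqref{eq-penalty} fails for some $z$ and $a$, and let
$y=\de(z)$, $S=a+W(z)$ and $t=u(z)+\frac12S$. Then
\begin{equation} \label{eq-fail}
\begin{aligned}
    u&\ge t-2(3R)^\al S &&\text{in } Q(z),\\
    u&\ge t &&\text{at the nonexceptional points of the bottom}.
\end{aligned}
\end{equation}
For $W=\de^\al$ there are no exceptional points. Then (D), applied to
$\{x:\de(x)>\eta y\}$ and $B(z,Ry)$, gives
$\frac12S\le2AR^{-\sigma}(3R)^\al S$, which contradicts \eqref{eq-R}. Hence $\de^\al$ is
a penalty, and density follows from Theorem~\ref{thm-min}.

Assume now that $\bdy\Om$ is uniformly perfect. Fix $\eta$ so small that
Lemma~\ref{lem-small-ball} applies and $2(2R\eta^{1/2})^\al\le\frac14$. Define
$\beta$, $q$ and $\tau$ by
\[
    (2R/\eta)^\beta=2,\quad 2^q=16R \quad\text{and}\quad \tau=\beta/q.
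\]
Given a finite nonzero measure $\nu$ on $\bdy\Om$, let
\[
   W(x)=\sup_{r\ge\de(x)}W_r(x), \quad\text{where }
   W_r(x)=\Bigl(\frac{\de(x)}{r}\Bigr)^\al\frac{\nu(B(x,r))^q}{r^\beta}.
\]
This function is positive and finite. Writing $r=\la\de(x)$ with $\la\ge1$, we see
that it is lower semicontinuous. We show that it is a penalty. Let $z\in\Om$ and
$y=\de(z)$. For $r\ge\de(x)$ we have $B(x,r)\subset B(z,r+\rho(x,z))$ and
$r+\rho(x,z)\ge y$, so that
\[
   W_r(x)\le\Bigl(\frac{\de(x)}{y}\Bigr)^\al
   \Bigl(1+\frac{\rho(x,z)}{r}\Bigr)^{\al+\beta}W(z).
\]
This gives the growth condition in Definition~\ref{def-penalty}. If $x\in Q(z)$, then
$(1+\rho(x,z)/r)^\beta\le2$, and \eqref{eq-W-box} follows as well. If $x$ lies on
the bottom and $r\ge\eta^{1/2}y$, then we get
$W_r(x)\le2(2R\eta^{1/2})^\al W(z)\le\frac14W(z)$. An exceptional point $x$ must
therefore have $W_r(x)>\frac14W(z)$ for some $r\in[\eta y,\eta^{1/2}y]$, and thus
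\[
    \nu(B(x,\eta^{1/2}y))^q>\tfrac14(\eta y)^\beta W(z).
\]
On the other hand,
\[
    \nu(B(z,2Ry))^q\le(2R)^\al(2Ry)^\beta W(z)\le4R(\eta y)^\beta W(z).
\]
By the choice of $q$, the ball $B(x,\eta^{1/2}y)$ carries more than half of the
mass of $B(z,2Ry)$. Any two such balls intersect, and so all exceptional points lie in
$B(\zeta,3\eta^{1/2}y)$ for some $\zeta\in\bdy\Om$. If \eqref{eq-penalty} failed, then
\eqref{eq-fail} and Lemma~\ref{lem-small-ball} would give
$\frac12S\le6AR^{-\sigma}(3R)^\al S$, again contradicting \eqref{eq-R}. Thus $W$ is a
penalty.

Now let $Z\subset\bdy\Om$ satisfy $\HH^\tau(Z)=0$. There are $\xi_k\in\bdy\Om$ and
$0<r_k\le1$ with $\sum_{k=1}^\infty r_k^\tau<\infty$, such that each point in $Z$
belongs to infinitely many of the balls $B(\xi_k,r_k)$. Let $\nu$ be the sum of the
point masses $r_k^\tau$ at $\xi_k$. If $\xi\in\bdy\Om\cap B(\xi_k,r_k)$ and $x$ is given
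by Lemma~\ref{lem-cork} with $r=r_k$, then $x\in\Gamma_{8A}(\xi)$ and
\[
    W(x)\ge W_{2r_k}(x)\ge(16A)^{-\al}2^{-\beta}.
\]
Hence $W$ does not have nontangential limit zero at any point in $Z$. By
Theorem~\ref{thm-min}, the Bourgain points outside $Z$ are dense in $\bdy\Om$. As $Z$
was an arbitrary $\HH^\tau$-null set, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The space $X$ is quasiconvex, see \cite[Theorem~4.32]{BB}, and is thus biLipschitz
equivalent to a geodesic space. Such a change of the metric only affects the
constants in the assumptions. We can therefore assume that $X$ is geodesic, that
$\diam\Om=1$ and that $u\ge0$. Then $d_M(x,z)=d(x,z)$ if $d(x,z)<\de(x)$, and $\de(x)$ is
also the $d_M$-distance from $x$ to $\bdy_P\Om$. By Theorem~\ref{thm-ABBS}, the space
$(\Om,d_M)$ is as in Section~\ref{sect-uniform}, with boundary $\bdy_P\Om$. Now
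combine Lemma~\ref{lem-HD} with Theorem~\ref{thm-abstract}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-plane}]
By Lemma~\ref{lem-HD-plane} we can apply Theorem~\ref{thm-abstract} to
$u\circ\varphi-\inf u$ in the (rescaled) disk. By Beurling~\cite{Be}, $\ga_\xi$ is
rectifiable for all $\xi$ outside a set of logarithmic capacity zero, and such a set
has dimension zero. A curve in $\Om$ which ends at a boundary point determines a
prime end with singleton impression, by \cite[Lemma~7.7]{ABBS}. The last statement
follows from the interior gradient estimate and Koebe's distortion theorem.
\end{proof}

For harmonic functions, the mean value property provides better penalties. We write
$\omega(x,E)$ for the harmonic measure in $\Om$.

\begin{proof}[Proof of Theorem~\ref{thm-chord-arc}]
We assume that $\diam\Om=1$ and let $\rho$ be the Euclidean metric. Let $v$ be a
positive harmonic function in $\Om$. We first show that $W=(\de^\al v)^{1/2}$ is a
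penalty for $u$, for all small $\al>0$. The growth condition follows from
Lemma~\ref{lem-chain}\,\ref{ch-c} applied to $v$. Let $y=\de(z)$, and let $m$ be the
harmonic measure at $z$ of the open set $\{x\in\Om\cap B(z,Ry/2):\de(x)>\eta y\}$. It is
a probability measure on $Q(z)$. By the exterior corkscrew condition, its mass outside
the bottom is at most $CR^{-\sigma}$, where $C$ and $0<\sigma\le1$ depend only on
$\Om$. If $\al\le\sigma/2$, then for large $R$ and small $\eta$,
\[
   \int\Bigl(\frac{\de}{y}\Bigr)^\al\,dm\le\eta^\al+CR^{\al-\sigma}\le\frac14.
\]
Since $\int v\,dm=v(z)$, the Cauchy--Schwarz inequality gives
$\int W\,dm\le\frac12W(z)$. The mean of the left-hand side of \eqref{eq-penalty} is
thus at most $u(z)+\frac12(a+W(z))$, and \eqref{eq-penalty} follows.

Let $Z\subset\bdy\Om$ and $\HH^\tau(Z)=0$ for some $0<\tau<n-1$. Choose balls
$B(\xi_k,r_k)$ as in the proof of Theorem~\ref{thm-abstract}, with dyadic radii, and
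let $O_j$ be the union of the sets $\bdy\Om\cap B(\xi_k,2r_k)$ for which
$r_k=2^{-j}$. Then $\HH^{n-1}(O_j)\le C2^{-j(n-1-\tau)}$. By
David--Jerison~\cite{DJ} and Semmes~\cite{Se} (Dahlberg~\cite{Da} for Lipschitz
domains), for fixed $x_0\in\Om$ there are $C,\theta>0$ such that
$\omega(x_0,E)\le C\HH^{n-1}(E)^\theta$ for all Borel sets $E\subset\bdy\Om$. Hence
\[
    v=1+\sum_{j=0}^\infty2^{\al j}\omega(\,\cdot\,,O_j)
\]
is harmonic if $\al<\theta(n-1-\tau)$. Let $\xi\in\bdy\Om\cap B(\xi_k,r_k)$ with
$r_k=2^{-j}$, and let $x$ be given by Lemma~\ref{lem-cork} with $r=r_k$. The exterior
corkscrew condition and Harnack's inequality give
$\omega(x,O_j)\ge\omega(x,\bdy\Om\cap B(\xi,r_k))\ge1/C$, and so $W(x)\ge1/C$. As
before, Theorem~\ref{thm-min} shows that the Bourgain points outside $Z$ are dense.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm-abstract} is unchanged if $\psi$ is formed from a
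continuous mapping $f=(u,f_2,\ldots,f_n)$, as long as (H) holds for this larger $\psi$.
It then bounds the variation of all of $f$. By the Schwarz lemma, see
Vuorinen~\cite[Theorem~11.2]{Vu}, this applies to quasiregular mappings of the ball
with $u>0$. For analytic functions we recover Bourgain's solution of Rudin's problem.
\end{remark}

\section{John domains}
\label{sect-John}

In view of Theorem~\ref{thm-ABBS}, one might expect Theorem~\ref{thm-main} to hold in
John domains, at least along one suitably chosen John curve. We shall see that this
is false already for $p=2$. A curve $\ga:[0,1)\to\Om$ is \emph{nontangential} if it
tends to some $\xi\in\bdy\Om$ and $|\ga(t)-\xi|\le a\de(\ga(t))$ for some $a$ and
all $t$.

\begin{thm} \label{thm-John}
There is a bounded John domain $\Om\subset\R^2$, whose complement is uniformly
$p$-fat for all $p>1$, and a bounded harmonic function in $\Om$ which does not have a
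limit along any nontangential curve.
\end{thm}

The domain is built from narrow sectors with a small opening at the tip. Brownian
motion is much more likely to reach the region near the tip through this opening than
through the sector, whereas a nontangential curve has to pass through the sector.

Let $0<\theta\le\pi/24$ and $0<\eps_k<\frac1{100}$, $k=1,2,\ldots$, be numbers to be
chosen later, and put
\[
   F_\eps=\bigl\{re^{\pm i\theta}:\eps\le r\le\tfrac12\bigr\}
   \quad\text{and}\quad
   \Sigma_\eps=\bigl\{re^{it}:\eps<r<\tfrac12 \text{ and } |t|<\theta\bigr\}.
\]
The Whitney squares of an open set $V$ are closed dyadic squares $Q$ with disjoint
interiors which cover $V$ and satisfy $\diam Q\le\dist(Q,\bdy V)\le4\diam Q$. The
\emph{Whitney disk} of $Q$ is the closed concentric disk whose radius is a quarter of
the side length of $Q$.

We define generations of disks $B$, each with a \emph{wall} $F(B)$. Generation $0$
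consists of $\D$, with wall $\bdy\D$, and its children are the Whitney disks of $\D$.
Let $B$ be of generation $k\ge1$, and use a translation and a dilation to make $B$ the
closed unit disk. In these coordinates $F(B)=F_{\eps_k}$, and the children of $B$ are
those Whitney disks of $\R^2\setm F(B)$ whose squares lie in the interior of $B$.
Finally, let $\Om$ be $\D$ minus the closure of the union of all walls.

The children of $B$ are less than half as large as $B$ and accumulate only at $F(B)$.
So $B\setm\Om$ is covered by $F(B)$ and the children of $B$. If $B\ne\D$, then the open
annulus between $B$ and $2B$ lies in $\Om$. Let $\Om_B$ be the set obtained from
$\frac32B$ (from $\D$ if $B=\D$) by removing $F(B)$ and the interiors of $\frac32B'$
for all children $B'$. Then $0\in\Om_\D$, and
\begin{equation} \label{eq-OmB}
    \dist(x,F(B))\le C\de(x) \quad\text{for } x\in\Om_B,
\end{equation}
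with an absolute constant $C$. A curve in $\frac32B\setm F(B)$ (in $\D$ if $B=\D$) with
endpoints in $\Om_B$ can be \emph{diverted} into $\Om_B$, by replacing its passages
through the disks $\frac32B'$ with the shorter arcs of their boundaries. This increases
lengths, and changes distances to $F(B)$, at most by absolute factors.

\begin{lem} \label{lem-John}
The set $\Om$ is a John domain, and its complement is uniformly $p$-fat for all $p>1$.
\end{lem}

\begin{proof}
Every $x\in\Om$ belongs to some $\Om_B$. If $B\ne\D$, then we join $x$ to the circle
$\bdy\bigl(\frac32B\bigr)$ as follows, using the coordinates of $B$ and $\eps=\eps_k$. If
$|x|\le\eps$, we go straight to the origin and continue along the negative real axis.
Otherwise we follow the circle with radius $|x|$ to the real axis, without crossing the
rays with arguments $\pm\theta$, and continue radially outwards. This curve satisfies
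$t\le C(\theta)\dist(\ga(t),F(B))$. After diverting it, we get
$t\le C(\theta)\de(\ga(t))$ by \eqref{eq-OmB}. At the endpoint, $\de$ is at least half the
radius of $B$, and we repeat the procedure in the parent of $B$. In $\D$ we use the
diverted segment to the origin. As the radii grow geometrically, the concatenated curve
is a John curve with a constant depending only on $\theta$.

Next, let $\xi\in\D\setm\Om$ and $0<r\le1$. Let $B$ be the smallest disk in the
construction which contains $\xi$ and has radius at least $r/60$. Then $\xi$ lies on
$F(B)$ or in a child of $B$ with radius less than $r/60$, and in both cases
$\dist(\xi,F(B))\le r/2$. Hence $B(\xi,r)\setm\Om$ contains a continuum with diameter
comparable to $r$. For $\xi\notin\D$ this is obvious.
\end{proof}

In particular, $\Om$ is regular for the Dirichlet problem. We write
$\omega(x,E)=\omega(x,E\cap\bdy\Om)$ and $\omega(E)=\omega(0,E)$. Let $N\ge3$, and let $B$
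be a disk of generation $k\ge1$ such that $\eps:=\eps_k<(4N)^{-2}$. In the coordinates of
$B$, let $B^*$ be a child whose square contains the point $N\eps$ on the real axis, and let
\[
   O(B)=\bigl\{x\in\bdy\Om\cap\Sigma_\eps:\tfrac12\sqrt\eps\le|x|\le2\sqrt\eps\bigr\}.
\]
The square of $B^*$ has diameter at most $N\eps\sin\theta$, and so
\begin{equation} \label{eq-Bstar}
    B^*\subset\bigl\{x\in\Sigma_\eps:\tfrac12N\eps<|x|<\tfrac12\sqrt\eps\bigr\}.
\end{equation}

\begin{lem} \label{lem-hm}
All walls have zero harmonic measure. Moreover, $\theta$ and $\beta>0$ can be fixed so that
in the situation above,
\[
    \omega(B^*)\ge\frac{\eps^\beta}{C_N}\,\omega(B), \qquad
    \omega(O(B))\le C_N\eps\,\omega(B^*),
\]
and $\omega(x,O(B))\ge\frac9{10}$ for all $x\in\Om\cap\Sigma_\eps$ with $|x|=\sqrt\eps$.
Here $C_N$ depends only on $N$.
\end{lem}

\begin{proof}
Let $F$ be a wall and $v=\omega(\,\cdot\,,F)$. Extended by zero, $v$ is subharmonic in
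$\R^2\setm F$. Each point of $\Om$ close to $F$ lies in a Whitney square which contains the
wall of a child. That wall has size comparable to the square, and $v$ vanishes on it. Hence
$v\le1-c$ near $F$ for an absolute constant $c>0$. The maximum principle gives
$v\le(1-c)v$, and so $v=0$.

Now use the coordinates of $B$ and let $x_B=-\frac32$. We have
$\omega(\,\cdot\,,B)\ge1/C$ on the circle $|x|=\frac32$. Harnack's inequality on this circle
and the maximum principle outside it show that
\begin{equation} \label{eq-pole}
    C^{-1}\omega(x_B,E)\omega(B)\le\omega(E)\le C\omega(x_B,E)\omega(B)
\end{equation}
for all Borel sets $E\subset B$, with an absolute constant $C$.

Follow the real axis from $x_B$ to the square of $B^*$, continue within this square to
$\bdy\bigl(\frac32B^*\bigr)$, and divert the resulting curve. By \eqref{eq-OmB} we get a
Harnack chain in $\Om$. The part corresponding to $[x_B,-\eps]$ needs at most
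$C\log(1/\eps)$ disks, where $C$ is independent of $\theta$, and the rest needs at most
$C(N,\theta)$ disks. At the end of the chain, $\omega(\,\cdot\,,B^*)\ge1/C$. Thus
\begin{equation} \label{eq-lower}
    \omega(x_B,B^*)\ge\eps^\beta/C(N,\theta),
\end{equation}
where $\beta$ is an absolute constant. We now fix $\theta$ so that
$\kappa:=\pi/4\theta\ge\max\{6,2\beta+2\}$.

Consider Brownian motion started at radius $r$ in the sector $|{\arg x}|<\theta$, and let
$\la>1$. Comparison with the harmonic functions $r^{\pm\kappa}\cos\kappa t$ shows that each
of the radii $\la r$ and $r/\la$ is reached before the sides with probability at most
$\sqrt2\la^{-\kappa}$. Since $F(B)$ has zero harmonic measure, it follows that
$1-\omega(x,O(B))\le2\sqrt2\cdot2^{-\kappa}\le\frac1{10}$ if $x\in\Om\cap\Sigma_\eps$ and
$|x|=\sqrt\eps$.

Finally, let $m$ be the supremum of $\omega(\,\cdot\,,O(B))$ over the two arcs
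$|x|=2\eps$ and $|x|=\frac14$ in $\Om\cap\Sigma_\eps$. A path which starts outside
$\Sigma_\eps$ has to meet one of these arcs before it reaches $O(B)$. Hence
$\omega(\,\cdot\,,O(B))\le m$ in $\Om\setm\Sigma_\eps$. A path which starts on one of the arcs
and ends in $O(B)$ must either leave $\Sigma_\eps$ through the nearest end, or reach the set
$\frac12\sqrt\eps\le|x|\le2\sqrt\eps$ within $\Sigma_\eps$. Therefore
\[
    m\le\sqrt2\cdot2^{-\kappa}m+\sqrt2(8\sqrt\eps)^\kappa,
\]
and so $\omega(x_B,O(B))\le m\le C\eps^{\beta+1}$. Together with \eqref{eq-pole} and
\eqref{eq-lower}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-John}]
We divide the generations $k\ge1$ into consecutive finite blocks, numbered by
$N=3,4,\ldots$. Throughout block $N$ we use the same value $\eps_k=\eps<(4N)^{-2}$, chosen so
that $C_N\eps\le2^{-N}$. The length $l$ of the block is chosen so that
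$(1-\eps^\beta/C_N)^l<2^{-N}$.

Fix $N$. By Lemma~\ref{lem-hm}, the disks $B^*$, with $B$ in block $N$, cover $\bdy\Om$ up to
a set of harmonic measure less than $2^{-N}$. Any two of them are nested or disjoint. We can
therefore choose finitely many disks $B_1,\ldots,B_J$ in the block, such that the $B_j^*$ are
pairwise disjoint and the compact set $Z=\bdy\Om\setm\bigcup_jB_j^*$ satisfies
$\omega(Z)<2^{-N}$. Let $Z'\supset Z$ be open in $\bdy\Om$ with $\omega(Z')<2^{-N}$, and put
\[
    E_N=Z'\cup\bigcup_{j=1}^JO(B_j).
\]
Then $\omega(E_N)\le2^{-N}+2^{-N}\sum_j\omega(B_j^*)\le2^{1-N}$.

We claim that there is $d_N>0$ with the following property. If $\ga$ is a curve in $\Om$ from
$0$ to $\xi\in\bdy\Om$ with $|\ga(t)-\xi|\le N\de(\ga(t))$ for all $t$, then $\ga$ contains a
point $x$ such that
\begin{equation} \label{eq-trap}
    \de(x)\ge d_N \quad\text{and}\quad \omega(x,E_N)\ge\tfrac9{10}.
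\end{equation}
By regularity, there is $0<r<\de(0)$ such that $\omega(x,Z')\ge\frac9{10}$ whenever
$\dist(x,Z)\le r$. If $\xi\in Z$, then we take $x\in\ga$ with $|x-\xi|=r$, and note that
$\de(x)\ge r/N$. If instead $\xi\in B_j^*$, then we use the coordinates of $B_j$. By
\eqref{eq-Bstar}, $\ga$ has to enter the set $\{x\in\Sigma_\eps:|x|<\sqrt\eps\}$ through one
of its two bounding arcs. On the arc with radius $\eps$ we have
\[
    N\de(x)\le N\theta\eps<\tfrac16N\eps\le\bigl(\tfrac12N-1\bigr)\eps\le|x-\xi|,
\]
so $\ga$ does not meet this arc. It therefore contains a point $x\in\Sigma_\eps$ with
$|x|=\sqrt\eps$. Here $\de(x)\ge\sqrt\eps/2N$, and $\omega(x,O(B_j))\ge\frac9{10}$ by
Lemma~\ref{lem-hm}. As there are only finitely many $B_j$, the claim follows.

By Harnack's inequality, we can choose $N_1<N_2<\ldots$ so that
\[
    \omega\Bigl(x,\bigcup_{N\ge N_{k+1}}E_N\Bigr)\le\frac1{10}
    \quad\text{whenever } \de(x)\ge d_{N_k}.
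\]
Let $f(\xi)=(-1)^k$ if $k$ is the largest index such that $\xi\in E_{N_k}$, and let $f(\xi)=0$
if there is no largest such index. Let $u(x)=\int f\,d\omega(x,\cdot\,)$.

Any nontangential curve $\ga$ can be prolonged so that it starts at $0$. For all large $k$, it
then contains a point $x_k$ satisfying \eqref{eq-trap} with $N=N_k$. The set where $f=(-1)^k$
has harmonic measure at least $\frac45$ at $x_k$, and so $(-1)^ku(x_k)\ge\frac35$. Since
$\omega(E_N)\to0$, the points $x_k$ leave every compact subset of $\Om$. Thus $u$ has no limit
along $\ga$.
\end{proof}

The example leaves the following question open.

\begin{openprob}
Let $\Om$ be inner uniform and assume only that $X\setm\Om$ has positive capacity. Does every
positive $p$-harmonic function in $\Om$ have at least one Bourgain point?
\end{openprob}

\section*{Appendix. Harnack and decay estimates}
\addcontentsline{toc}{section}{Appendix}
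\setcounter{section}{1}
\setcounter{thm}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{\Alph{section}}

Here we verify (H) and (D), using the following known estimates. Balls are taken in $X$ unless
otherwise stated. By a \emph{truncated solution} in an open set $V$ we mean a bounded continuous
function $h\ge0$ in $N^{1,p}_{\rm loc}(V)$ which is $K$-quasiharmonic in $\{x:h(x)>0\}$. Such
functions are quasisubminimizers in $V$.

\begin{thm} \label{thm-known}
Assume that $X\setm\Om$ is uniformly $p$-fat. There are $C>2$ and $0<\sigma\le1$, depending only
on $p$, $K$ and the doubling, Poincar\'e and fatness constants \textup{(}including
$r_0/\diam\Om$\textup{)}, such that the following hold.
\begin{enumerate}
\item \label{k-a}
If $v\ge0$ is $K$-quasiharmonic in $B(x,Cr)\subset\Om$, then
$\sup_{B(x,r)}v\le C\inf_{B(x,r)}v$.
\item \label{k-b}
If $h\le S$ is a truncated solution in $B(x,Cr)\subset\Om$ and $h\le S-a$ in $B(x,r)$, where
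$a\ge0$, then $h\le S-a/C$ in $B(x,2r)$.
\item \label{k-c}
If $\xi\in\bdy\Om$, $0<s\le r\le\diam\Om$ and $h$ is a truncated solution in $B(\xi,r)$ which
vanishes outside a compact subset of $\Om$, then
\[
    \sup_{B(\xi,s)}h\le C\Bigl(\frac sr\Bigr)^\sigma\sup_{B(\xi,r)}h.
\]
\end{enumerate}
\end{thm}

Parts \ref{k-a} and \ref{k-b} are the Harnack inequality and the weak Harnack inequality for
$S-h$, due to DiBenedetto--Trudinger~\cite{DT} in $\R^n$ and to
Kinnunen--Shanmugalingam~\cite{KS} in metric spaces. Part \ref{k-c} is the pointwise boundary
estimate of J.~Bj\"orn~\cite{JB} in the case of a fat complement. It is applied in the union of
$\{x:h(x)>0\}$ and a small set $\Om\cap B(\xi,\eps)$ on which $h=0$.

\begin{lem} \label{lem-HD}
Assume that $X$ is geodesic and that $\Om$ is inner uniform with uniformly $p$-fat complement.
Then every $K$-quasiharmonic function $u$ in $\Om$ satisfies \textup{(H)} and \textup{(D)} in
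$(\Om,d_M)$, with constants independent of $u$.
\end{lem}

\begin{proof}
Condition (H) follows from Theorem~\ref{thm-known}\,\ref{k-a}, applied to
$u-\inf_{B(x,\de(x)/2)}u$.

Let $G$, $x$, $r$ and $t$ be as in (D). If $r>\diam\Om$, then $u\ge t$ in $G$ by the minimum
principle. If $\de(x)\ge r/12$ or $u(x)\ge t$, there is nothing to prove. Otherwise, let $U$ be
the component of $G\cap B(x,r/3)\cap\{u<t\}$ which contains $x$. Then $\overline U$ is a compact
subset of $\Om$ and lies in the $d_M$-ball with center $x$ and radius $r$. Hence $u=t$ on
$B(x,r/3)\cap\bdy U$, and $h=(t-u)\chi_U$ is a truncated solution in $B(x,r/3)$. Let
$\xi\in\bdy\Om$ satisfy $d(x,\xi)=\de(x)$. Now (D) follows from
Theorem~\ref{thm-known}\,\ref{k-c} with the radii $2\de(x)$ and $r/4$.
\end{proof}

\begin{lem} \label{lem-HD-plane}
Let $\varphi$ map $\D$ conformally onto a bounded domain $\Om\subset\R^2$ and let $u$ be
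$K$-quasiharmonic in $\Om$. Then $u\circ\varphi$ satisfies \textup{(H)} and \textup{(D)} in $\D$,
with constants depending only on $p$ and $K$.
\end{lem}

\begin{proof}
For $x\in\D$, write $\de(x)=1-|x|$ and $\Delta(x)=\dist(\varphi(x),\bdy\Om)$. The complement of
$\Om$ is $p$-fat at all scales, with a constant depending only on $p$. Condition (H) follows from
Theorem~\ref{thm-known}\,\ref{k-a} and Koebe's theorems.

Let $x\in G\Subset\D$ with $\de(x)\le\frac1{11}$, and let $V=\D\cap B(x,10\de(x))$. Assume that
$u\circ\varphi\ge t$ on $V\cap\bdy G$. Then $h=(t-u)_+\chi_{\varphi(G)}$ is a truncated solution
in $\varphi(V)$. Let $S=\sup_{\varphi(V)}h$. We first show that
\begin{equation} \label{eq-one-step}
    h(\varphi(x))\le\theta S, \quad\text{where } \theta=\theta(p,K)<1.
\end{equation}
We use two classical facts from Pommerenke~\cite[Corollary~4.18 and Theorem~4.20]{Po}. First,
there is a hyperbolic geodesic from $x$ to the arc $\bdy\D\cap B(x/|x|,\de(x))$ whose image has
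length at most $C\Delta(x)$. It lies in $B(x,3\de(x))$. The length of the image is comparable to
the integral of $\Delta$ with respect to hyperbolic length. For each $\eps>0$, the geodesic
therefore contains a point $x'$, within hyperbolic distance $C/\eps$ from $x$, such that
$\Delta(x')\le\eps\Delta(x)$.

Second, by the Gehring--Hayman theorem, the image of a hyperbolic segment has diameter at most
$C$ times that of the image of any curve with the same endpoints. A hyperbolic segment from $x'$
to $\D\cap\bdy V$ contains an arc with diameter comparable to $\de(x)$, within bounded hyperbolic
distance from $x$. By Koebe's theorems, its image has diameter at least $\Delta(x)/C$. Hence there
is an absolute constant $0<c<1$ such that the component $U$ of
$\Om\cap B(\varphi(x'),c\Delta(x))$ containing $\varphi(x')$ lies in $\varphi(V)$.

Now $h\chi_U$ is a truncated solution in $B(\varphi(x'),c\Delta(x))$. Apply
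Theorem~\ref{thm-known}\,\ref{k-c} at a boundary point closest to $\varphi(x')$, with the radii
$2\eps\Delta(x)$ and $c\Delta(x)/2$. For small $\eps=\eps(p,K)$, it shows that $h\le\frac12S$ in
$B(\varphi(x'),\Delta(x'))$. A bounded number of applications of
Theorem~\ref{thm-known}\,\ref{k-b}, in small disks along the image of the geodesic from $x'$ to
$x$, gives \eqref{eq-one-step}.

Finally, let $G$, $x$, $r$ and $t$ be as in (D). As in the previous proof, we can assume that
$r\le2$ and $\de(x)<r/100$. Let $m(s)$ be the supremum of $(t-u\circ\varphi)_+$ over
$G\cap B(x/|x|,s)$. Applying \eqref{eq-one-step} at each point in $G\cap B(x/|x|,s/11)$ shows that
$m(s/11)\le\theta m(s)$ for $s\le r/2$. Iterating this inequality yields (D).
\end{proof}

\end{document}
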